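\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\P{\mathbb P}\def\A{\mathbb A}\def\Gm{\mathbb G_m}
\def\O{\mathcal O}\def\N{\mathcal N}\def\G{\mathcal G}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}\def\End{{\rm End}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{On the average size of the $3$-Selmer group of\\ elliptic curves having two marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Consider the family
\[
F_2=\{y^2+a_1xy+a_3y=(x-a_2)(x-a_2')(x-a_2'')\;:\;a_2+a_2'+a_2''=0,\ \Delta\ne0\},
\]
with integer coefficients, of elliptic curves over $\Q$ having the two marked points $P=(a_2,0)$ and $P'=(a_2',0)$. We order it by the height
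\[
{\rm ht}(E)=\max\{|a_1|^{12},|a_2|^6,|a_2'|^6,|a_2''|^6,|a_3|^4\}.
\]
Let $F_0$ and $F_1$ be the corresponding families with no marked point and with one marked point. The heuristics of Poonen and Rains \cite{PR} predict that the $p$-Selmer group has average size $p^j(p+1)$ in $F_j$.

For $p=3$, the value $4$ in $F_0$ is due to Bhargava and Shankar \cite{BS}, and the value $12$ in $F_1$ is part of the main theorem of Bhargava and Ho \cite[Theorem 1.1]{BH}. In $F_2$, that theorem treats only the $2$-Selmer group, whose average size it bounds by $12$; see also Thorne \cite{Th} for function fields and Laga \cite{La} for a generalization. To our knowledge, it was not known whether the average size of the $3$-Selmer group in $F_2$ is finite. In this article we determine it.

\begin{theorem}\label{main}
When the elliptic curves in $F_2$ are ordered by height, the average size of the $3$-Selmer group is $36$.
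\end{theorem}

The result is unaffected by local conditions. As in \cite{BH}, a subfamily of $F_2$ is called \emph{large} if it is cut out by a congruence condition modulo a power of each prime $p$, and if for almost all $p$ this condition admits every curve with $p^2\nmid\Delta$. Examples are the minimal members of $F_2$ and the members with squarefree discriminant.

\begin{theorem}\label{large}
The average size of the $3$-Selmer group is $36$ in every nonempty large subfamily of $F_2$.
\end{theorem}

This lowers the bound $7/2$ obtained in \cite{BH} for the average rank.

\begin{theorem}\label{rank}
In every nonempty large subfamily of $F_2$, the limsup of the average rank is at most $19/6$, and the curves of rank $2$ or $3$ have lower density at least $5/8$.
\end{theorem}

Our method gives no error term, and it does not address the higher moments predicted in \cite{PR}.

\subsection*{Method of proof}

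The averages in \cite{BH} are obtained by counting lattice points in coregular representations. We know of no such representation for the present problem. Instead, we view a Selmer element as a plane cubic and cut it with a line, which gives a cubic ring. The marked points give two ideal classes of this ring, and these determine a lattice of rank $6$. The Selmer element is recovered from a sublattice of rank $3$.

There are about as many of these lattices as there are curves, so a typical lattice contributes only boundedly many sublattices. We must therefore show that the lattices equidistribute. They form packets of torus orbits like those in \cite{ELMV}, but the torus is not maximal. We group the packets by the leading coefficient of the binary cubic form, a device also used in \cite{BSS}. Each group then comes from one orbit of $\SL_3^3$ in a homogeneous space of $E_6$, to which a theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV} applies. The underlying relation between $\SL_3^3$ and the minimal nilpotent orbit of $E_6$ is known in another context \cite{MT}.

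The scarcity of points in each lattice also obstructs the geometric sieve of \cite{Ek,Bh}, which needs many points on a line. We produce many points by following the torus flow, and replace the line by an auxiliary polynomial.

\section{Outline of proof}

Write $\vec a=(a_1,a_2,a_2',a_3)$ and $|\vec a|={\rm ht}^{1/12}$. Scalars act on $\vec a$ with weights $1,2,2,3$, so there are $\asymp X^8$ curves with $|\vec a|<X$. An integral $\vec a$ is \emph{minimal} if $p^{-1}\cdot\vec a$ is nonintegral for every prime $p$. We write $S(E)$ for the $3$-Selmer group, and $S'(E)$ for its subgroup generated by $P$ and $P'$. For an algebraic group $G$ we put $[G]=G(\Q)\backslash G(\A)$, and for real $x$ we put $x^+=\max(x,0)$.

We have $\#S'(E)=9$ for $100\%$ of the curves \cite[Theorem 10.1]{BH}. It thus remains to show that $S(E)\setminus S'(E)$ has average size $27$. The steps are as follows.
\begin{enumerate}
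\item We parametrize Selmer elements with a chosen line section by orbits of a torus on a Grassmannian (\S3).
\item We show that these orbits have integral representatives when the line is well chosen (\S4).
\item We discard the Selmer elements that come from rational points of small height (\S5).
\item We show that few of the others lie in a cusp (\S6).
\item We prove the equidistribution of the lattices of rank $6$ (\S7).
\item We bound the contribution of discriminants with a large square factor (\S8).
\item We evaluate the average as the product $9\cdot3$ of the Tamagawa numbers of the torus and of $\PGL_3$ (\S9).
\end{enumerate}

\section{Parametrization of Selmer elements}

\subsection{Plane cubics with a line section}

Let $k$ be a field of characteristic $0$. The vectors $\vec a$ with $\Delta\neq0$ classify elliptic curves with a nonzero differential and two points such that $P,P',P+P'\ne0$. A smooth ternary cubic $f(s_1,s_2,s_3)$ defines a curve $C$ with a residue differential $\omega_f$.

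Let $Y$ be the variety of pairs $y=(f,\vec a)$ with $\Delta\ne0$ in which $f$ and $\vec a$ have the same invariants $c_4,c_6$. The curve $E$ given by $\vec a$ is then the Jacobian of $C$. The group $\PGL_3$ acts on $Y$ by $(\gamma f)(s)=f(s\gamma)/\det\gamma$. It is transitive on each geometric fiber over $\vec a$, with stabilizer $E[3]$. The soluble $k$-orbits correspond to $E(k)/3E(k)$, and the locally soluble $\Q$-orbits correspond to $S(E)$; see \cite{BS}. We give $Y$ the volume form $dy=d\gamma\,d\vec a$.

Put
\[
g=f(0,s_2,s_3)=g_0s_2^3+g_1s_2^2s_3+g_2s_2s_3^2+g_3s_3^3,\qquad D={\rm disc}(g),\qquad Z=\{f=s_1=0\}.
\]
The group $U$ of substitutions adding multiples of $s_1$ to $s_2$ and $s_3$ fixes $g$. We will compare normalizations by means of the following lemma.

\begin{lemma}\label{units}
Let $\psi$ be a unit on the open set $g_3D\ne0$ of $Y$. If $\psi$ is invariant under all the scalings $(f,\vec a)\mapsto(f(\mu_1s_1,\mu_2s_2,\mu_3s_3),\mu\cdot\vec a)$, where $\mu=\mu_1\mu_2\mu_3$, then $\psi$ is constant.
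\end{lemma}

\begin{proof}
Pull $\psi$ back to $\SL_3$ along an orbit. Its divisor is supported on the two irreducible divisors $g_3=0$ and $D=0$. These have independent weights under the diagonal torus, so the divisor is zero. Hence $\psi$ depends only on $\vec a$.

It now suffices, by homogeneity, to see that the hypersurface $\Delta=0$ is irreducible. At a singular point $(x,y)$ put $x_1=x-a_2$, $x_2=x-a_2'$, $x_3=x-a_2''$. Then $y^2=-x_1x_2x_3$, $a_1y=\sum_{i<j}x_ix_j$ and $a_3=-2y-a_1x$. The solutions with $y\ne0$ form an irreducible threefold, and those with $y=0$ have dimension $2$.
\end{proof}

\subsection{Subspaces of a six-dimensional space}

Let $R_g$ be the cubic ring attached to $g$ by the Delone--Faddeev correspondence \cite{GGS}. Its standard basis is, up to signs, $1,g_3\theta,g_0/\theta$, where $\theta=s_3/s_2$. For primitive $g$ we have $Z={\rm Spec}\,R_g$, and the dual $R_g^*$ is an invertible $R_g$-module. Define
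\[
M_g=\{m\in\End(R_g):{\rm tr}(mr)=0\text{ for all }r\in R_g\},\qquad T_g=(R_g^\times/\Gm)^2.
\]
The module $M_g$ has rank $6$, and the basis of $R_g$ gives a generator of $\wedge^6M_g$. If $D\ne0$, then in the basis of idempotents $M_g$ consists of the matrices with zero diagonal.

The determinant is a cubic form on $M_g$. There is also a cubic form $\det^*$ on $M_g^*=\End(R_g)/R_g$, defined by
\[
\det(rb-br)=(1\wedge r\wedge r^2)\det\nolimits^*(b)\qquad(r\in R_g).
\]
It is a multiple of $b_{12}b_{23}b_{31}-b_{21}b_{32}b_{13}$. Its coefficients are integer polynomials in $g$, by Gauss's lemma.

Let $\N$ be the smooth variety of pairs $(g,n)$, where $g\ne0$ and $n=m_1\wedge m_2\wedge m_3$ is a nonzero decomposable element of $\wedge^3M_g$. Let $N$ be the span of the $m_i$. The element $(\alpha,\beta)\in T_g$ acts on $n$ by $m_i\mapsto\beta m_i\alpha^{-1}$, followed by multiplication by ${\rm Nm}(\alpha/\beta)$. We put
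\[
f_n=\det\Bigl(\sum s_im_i\Bigr),\qquad f_n^\perp=\det\nolimits^*\Bigl(\sum s_ib_i\Bigr),\qquad\Delta(n)=\Delta(f_n),
\]
where $b_1\wedge b_2\wedge b_3\in\wedge^3N^\perp$ corresponds to $n$ under $\wedge^3M_g\cong\wedge^3M_g^*$.

\begin{theorem}\label{param}
Suppose $D\ne0$. The $T_g(k)$-orbits of $n$ with $\Delta(n)\ne0$ are in natural bijection with the $U(k)$-orbits of those $y\in Y(k)$ with line section $g$ for which $P$ and $P'$ are represented by line bundles on $C$. If $f$ represents $\xi\in H^1(k,E[3])$, then $f_n$ has the same invariants as $f$ and represents an element of $\pm\xi+\langle P,P'\rangle$.
\end{theorem}

The condition on $P,P'$ holds if $C$ is soluble, or if $k=\Q$ and $C$ is locally soluble.

\begin{proof}
We use the theory of $3\times3\times3$ cubes \cite[\S5]{BHc}. If $\Delta(n)\ne0$, then
\[
C_n=\{(v,\lambda)\in\P(R_g)\times\P(R_g^*):\lambda(mv)=0\text{ for all }m\in N\}
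\]
is a smooth genus one curve. The two projections embed it by nonisomorphic line bundles $L_1,L_2$ of degree $3$, and $f_n=0$ is its embedding by $L_1^2L_2^{-1}$. The three plane cubics have the same invariants. Conversely, every such triple $(C,L_1,L_2)$ arises from the space of bilinear forms vanishing on $C$.

Given $y$, let $L_1=\O(1)\otimes P$ and $L_2=\O(1)\otimes P'^{-1}$. Since $L_i(-Z)$ is nontrivial of degree $0$, restriction to $Z$ makes $H^0(L_i)$ a free $R_g$-module of rank one. Choosing generators embeds $C$ in $\P(R_g)\times\P(R_g^*)$, with $Z$ going to the three pairs of dual basis vectors. These embeddings form a $T_g$-torsor. The bilinear forms vanishing on $Z$ are exactly those in $M_g$, so $N\subset M_g$. We normalize $n$ by requiring that $\omega_{f_n}$ pull back to $\omega_f$.

Given $n$, the curve $C_n$ contains $Z$, and $\O(Z)\not\cong L_i$ because $Z$ spans both planes. This recovers $P$, $P'$ and $\vec a$. Embed $C_n$ by $\O(Z)$ so that $Z$ is the zero scheme of $g$ in the line $s_1=0$, and scale the equation to restrict to $g$. This determines $f$ up to $U$ and the scaling of $s_1$, and the latter is fixed by the differential.
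\end{proof}

Thus the variety $\tilde Y$ of corresponding pairs $(y,n)$ is a $T_g$-torsor over an open subset of $Y$, and a $U$-torsor over an open subset of $\N$. Let $dt$ be the invariant volume form on $T_g$ given by the basis of $R_g$. Let $dn$ be the $\SL(M_g)$-invariant form on the fibers of $\N$ given by the generator of $\wedge^6M_g$, and let $d\upsilon$ be the standard form on $U$.

If $g_3\ne0$, then $P$ and $P'$ give determinantal representations \cite{Be}
\begin{equation}\label{detrep}
f=g_3\det(s_3-s_2\theta-s_1\theta')=g_3\det(s_3-s_2\theta-s_1\theta''),\qquad\theta',\theta''\in\End(R_g).
\end{equation}
Along $C$, the right kernel of the first matrix is $v$, and the left kernel of the second is $\lambda$. Put $u=a_2-a_2'$.

\begin{proposition}\label{const}
There are absolute constants $c,c',c''\in\Q^\times$ with the following properties.
\begin{enumerate}
\item[\rm(a)] The cubic $cf_n^\perp$ has the same invariants as $f$ and represents an element of $\pm\xi+\langle P,P'\rangle$.
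\item[\rm(b)] We have $un=c'g_3^3\bigwedge_{i=0}^2(\theta^i\theta'-\theta''\theta^i)$.
\item[\rm(c)] On $\tilde Y$ we have $dy\,dt=c''\,dg\,dn\,d\upsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The map $(v,\lambda)\mapsto(\lambda_iv_j)_{i\ne j}$ identifies the open torus of $\P^2\times\P^2$ with that of the hypersurface $\det^*=0$. It sends $C$ to $\P(N^\perp)$ by the complete system $M_g/N=H^0(L_1L_2(-Z))$. The plane $\P(N^\perp)$ meets the torus only in points of $C$, so $f_n^\perp$ is an equation for the image. The ratio of its differential to $\omega_f$ is unchanged by scalings, and Lemma \ref{units} applies.

(b) For $r\in R_g$, equation \eqref{detrep} gives $\lambda((r\theta'-\theta''r)v)=0$ on $C$. Hence $r\theta'-\theta''r\in N$. If $u\ne0$, the pairs $(\theta,\theta')$ and $(\theta,\theta'')$ are irreducible and not conjugate, so the wedge is nonzero. The function $u$ is a local equation for $P=P'$. A first order change in $P$ changes $(\theta,\theta')$ by something other than a conjugation, so the wedge vanishes to exactly first order along $u=0$. The ratio of the two sides is therefore a unit. Both sides scale by $\mu^3$.

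(c) Put $\nu=(\mu_2\mu_3)^3$. The forms $dy,dt,dg,dn,d\upsilon$ scale by $\mu^8,\nu^{-2},\nu^2,\mu^6\nu^{-3},\mu^2\nu^{-1}$, respectively. So Lemma \ref{units} applies again.
\end{proof}

\section{Integral representatives for Selmer elements}

\subsection{Local representatives}

\begin{lemma}\label{traces}
Suppose $g_3=1$. The trace of any word in $\theta,\theta'$ is a polynomial over $\Q$ in the coefficients of $f$ and the short Weierstrass coordinates of $P$. There are finitely many words $w_i$ such that every word is a combination of the $w_i$ with such polynomials as coefficients. Only finitely many primes occur in the denominators.
\end{lemma}

\begin{proof}
The pairs $(f,P)$, with $P$ on the affine Weierstrass curve and $f$ possibly singular, form a normal hypersurface. Outside codimension $2$, the cubic has at most one node and $P$ is a smooth point. There $P$ is a nontrivial line bundle of degree $0$ \cite{ART}, so the determinantal representation exists \'etale locally and its traces are regular. By normality they are regular everywhere. The rest follows because the trace ring of two generic matrices is a finite module over the finitely generated ring of invariants \cite{Pr}.
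\end{proof}

Let $\mathcal P$ be a finite set of places containing $\infty,2,3$, these primes, and those occurring in $c,c',c''$. We say that a ternary cubic, possibly singular, is \emph{smooth along $Z$} if $g\ne0$ and no point of $Z$ is a singular point of the cubic.

\begin{proposition}\label{integral}
Let $y=(f,\vec a)\in Y(\Q_v)$ be soluble, with $D\ne0$.
\begin{enumerate}
\item[\rm(a)] Suppose that $v=p\notin\mathcal P$, that $f$ and $\vec a$ are integral, that $g$ is primitive, and that the $\Z_p$-scheme $f=0$ is regular along $Z$. Then $n$ can be chosen in $\wedge^3M_g(\Z_p)$.
\item[\rm(b)] Suppose that $\vec a$ is bounded and that $f$ lies in a compact set of cubics smooth along $Z$. Then $n$ can be chosen bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat both parts together. In (a), ``bounded'' means integral, $O(u)$ means divisible by $u$, and $\bar f$ is the reduction of $f$. In (b), we may suppose that $f$ is close to a fixed cubic $\bar f$. By moving $P'$ slightly and passing to a limit, we may assume $u\ne0$.

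\smallskip
\emph{Case 1: $\bar f$ has a smooth rational point.} We choose two lattices in the manner of Ribet \cite{Ri}. The argument also works over finite extensions of $\Q_v$.

Temporarily make a bounded change of all three variables, and a bounded scaling, so that $f(0,0,1)=1$, $f(0,1,0)=0$ and $|\partial_3f(0,1,0)|\asymp1$. For a word $w$ in two letters, let $w'$ and $w''$ be its values in the representations belonging to $P$ and $P'$. In both, $\theta$ has the simple eigenvalue $0$. Its projectors $v'\lambda'$ and $v''\lambda''$ are given by the same bounded polynomial in $\theta$. The coordinates of $P$ and $P'$ are bounded and differ by $O(u)$. So Lemma \ref{traces} gives, for each word,
\begin{equation}\label{cong}
\lambda'w'v'=O(1),\qquad\lambda''w''v''=\lambda'w'v'+O(u).
\end{equation}

Among the vectors $w_i'v'$ choose a basis $b_1'v',b_2'v',b_3'v'$ with largest determinant. Among the covectors $\lambda''w_i''$ choose a basis in the same way. In these bases both representations are bounded, by Lemma \ref{traces} and Cramer's rule. Define a linear map $\mu$ by $\mu(b_j'v')=b_j''v''$; it is bounded by \eqref{cong}. Write $w'v'=\sum c_jb_j'v'$ and apply \eqref{cong} to $w_i(w-\sum c_jb_j)$. This shows that $\mu(w'v')=w''v''+O(u)$. Thus $\mu$ intertwines the two matrices of linear forms up to $O(u)$, and $\lambda''\mu v'=1+O(u)$.

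Now return to the original line $s_1=0$, choose $s_2,s_3$ with $|g_3|\asymp1$, and bring both matrices to the form \eqref{detrep}. They have corank one along $Z$ on $\bar f$, since corank two would give a singular point in (b) and a nonregular point in (a). Hence $\theta$ has a cyclic vector in each, and a bounded change of basis identifies both spaces with $R_g$. Then $\mu=r+O(u)$ with $r=\mu(1)$, and so $r\theta'-\theta''r=O(u)$. If $u$ is small, then $r$ has size $\asymp1$. In all cases the wedge in Proposition \ref{const}(b) is $O(u)$, and $n$ is bounded.

\smallskip
\emph{Case 2: $\bar f$ has no smooth rational point.} In (b), the line section of $\bar f$ is then irreducible. In (a), $\bar f$ is a triple line or three conjugate lines. So either $g$ is irreducible modulo $p$, or $Z$ reduces to a triple point of $\bar f$. In the latter case we put this point at $(0:1:0)$, and regularity makes $g$ an Eisenstein form. Then $R_g=\Z_p[\pi]$ with $\pi^3\in p\Z_p^\times$.

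Case 1 applies over the splitting field of $g$. In the Eisenstein case we first replace $f$ by the integral form $\pi^{-3}f(\pi^2s_1,s_2,\pi s_3)$, whose line section has unit discriminant. Thus some translate of $n$ under the split torus has bounded coordinates in the basis of idempotents. The real cocharacters that achieve this bound form a convex, Galois-stable set. It contains the only Galois-fixed cocharacter, namely $0$. So $n$ itself satisfies the bound. This finishes all but the Eisenstein case.

In that case, let $\deg m\in\frac13\Z$ be the least valuation of an entry of $m$ in the basis of idempotents. We have shown that $\deg n\ge0$. Since $p\ne3$, an element of degree $j/3$ has a leading term $\pi^i\mapsto c_i\pi^{i+j}$, with $c_0,c_1,c_2\in\F_p$ not all zero. For $M_g$ these leading terms form the two-dimensional space $c_0+c_1+c_2=0$.

As $C$ is soluble, $N$ contains some $m\ne0$ with $\det m=0$. One of its $c_i$ vanishes. Multiplying on the left and right by powers of $\pi$ is an operation of $T_g(\Q_p)$ that preserves $\deg n$, so we may assume that $\deg m=-1/3$ and $c_0=0$. Then $m$ preserves $\Z_p[\pi]$. Extend $m$ to a basis $m,m_2,m_3$ of $N$ with independent leading terms and $\deg m_2,\deg m_3\in\{0,\frac13,\frac23\}$. These two elements are integral. They cannot both have degree $\frac23$, because $pm$ has that degree. Writing $n=b\,m\wedge m_2\wedge m_3$, we get $v_p(b)\ge\frac13-1$. Hence $b\in\Z_p$.
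\end{proof}

Let $W\subset\N$ be the locus where $\Delta=d\Delta=0$ or $\Delta=D=0$.

\begin{proposition}\label{good}
Let $p\notin\mathcal P$.
\begin{enumerate}
\item[\rm(a)] Suppose that $(g,n)\in\N(\Z_p)$ has $D\Delta\ne0$, and that either $p^2\nmid\Delta$ or its reduction is outside $W$. Then $y$ can be chosen integral. Moreover, $f$ and the two plane images of $C_n$ have irreducible reductions with at worst a node. In particular, $C$ is soluble.
\item[\rm(b)] Every integral $y$ with $D\ne0$ and $p^2\nmid\Delta$ arises in this way. For such $y$ and $n$, the integral members of $U(\Q_p)y$ and $T_g(\Q_p)n$ are those of $U(\Z_p)y$ and $T_g(\Z_p)n$.
\item[\rm(c)] The set where $p^2\mid\Delta$ has measure $O(p^{-2})$ in $\N(\Z_p)$. For large $p$, the form $n\mapsto\Delta(n)$ is nonzero modulo $p$ for every primitive $g$.
\item[\rm(d)] Over $\Q$, the locus $W$ has codimension at least $2$, and $\vec a$ is a regular function on $\N$.
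\end{enumerate}
\end{proposition}

\begin{proof}
(a) If $p^2\nmid\Delta$, the three plane cubics of the cube are regular, with irreducible and at worst nodal fibers. The three matrices of linear forms then have corank at most one, so $C_n$ is isomorphic to each cubic. The finite flat subscheme $Z$ is a Cartier divisor. On the special fiber, $\O(Z)\not\cong L_i$ because $Z$ spans both planes. Also $L_1\not\cong L_2$, since otherwise $N$ would consist of alternating forms and $f_n$ would vanish.

These properties depend only on the reduction of $(g,n)$. A point outside $W$ has a lift with $p^2\nmid\Delta$, so they hold for it too. They show that $P,P',P+P'$ do not reduce to the origin, and hence that $\vec a$ is integral. Embedding by $\O(Z)$ gives an integral cubic whose line section has ring $R_g$. By the Delone--Faddeev correspondence, an integral change of variables brings it to the required form.

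(b) Existence follows from Proposition \ref{integral}(a). The minimal regular model has irreducible special fiber, so the lattices of sections of $\O(Z),L_1,L_2$ are unique up to scaling. This gives uniqueness.

(c) For $p^2\nmid\Delta$, each soluble orbit in $Y(\Q_p)$ contains one integral orbit, with the same stabilizer. Also $\#E(\Q_p)/3E(\Q_p)=\#E(\Q_p)[3]$. So the integral $y$ with $p^2\nmid\Delta$ have volume
\[
{\rm vol}(\PGL_3(\Z_p))\,{\rm vol}\{\vec a:p^2\nmid\Delta\}=1+O(p^{-2}).
\]
By (b) and Proposition \ref{const}(c), this is the integral of ${\rm vol}(T_g(\Z_p))^{-1}$ over the part $p^2\nmid\Delta$ of $\N(\Z_p)$. The integral over all of $\N(\Z_p)$ is also $1+O(p^{-2})$; see \eqref{kappa} below. This proves the first claim. For the second, apply (b) to a cubic with smooth reduction and the given line section modulo $p$.

(d) The codimension follows from (c) and the Lang--Weil estimate. A polar divisor of $\vec a$ would have a $\Z_p$-point reducing outside $W$ for some large $p$, contrary to (a).
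\end{proof}

\subsection{Global models}

A ternary cubic with $c_4=c_6=0$ can be driven to $0$ by a rational one-parameter subgroup. By compactness, at each $v\in\mathcal P$, a bounded element of $\PGL_3(\Q_v)$ halves the norm of any cubic whose norm is large compared with $|c_4|_v^{1/4}$ and $|c_6|_v^{1/6}$.

Accordingly, we fix a sufficiently divisible integer $m_0$ and a sufficiently large constant $C_0$. Let $\mathcal A(X)$ be the set of $\vec a=m_0\cdot\vec a_0$ with $\vec a_0$ minimal, $\Delta\ne0$ and $X/3\le|\vec a|\le2X$. For $\vec a\in\mathcal A(X)$, a \emph{model} of $\xi\in S(E)$ consists of
\begin{itemize}
\item an integral cubic $f$ such that $(f,\vec a)$ represents $\xi$, and
\item a Euclidean norm of covolume one on the lattice $\Z s_1+\Z s_2+\Z s_3$, such that $\|f\|\le C_0X$.
\end{itemize}
Models exist, by \cite[\S4]{BH} or \cite{CFS} outside $\mathcal P$ and by the preceding paragraph at $\mathcal P$. For the same reason, a representative with bounded denominators and norm $O(X)$ is within bounded distance of a model.

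Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of a model. Its \emph{shape} is a vector $z_1\le z_2\le z_3$ in $\frac13\Z^3$ with sum zero and $\lambda_i\asymp e^{z_i}$. A basis is \emph{reduced} if $s_1$ is a shortest vector and $|s_i|\asymp e^{z_i}$. In such a basis the form
\[
f_\infty=X^{-1}f(e^{z_1}s_1,e^{z_2}s_2,e^{z_3}s_3)
\]
is bounded. Since $f$ is not divisible by $s_1$ and is not singular at $(0:0:1)$, both $3z_2$ and $z_3-z_2$ are at most $\log X+O(1)$. Thus $z=O(\log X)$.

Fix a small $\rho>0$, to be specified in \S6. Define the \emph{depth} of a model to be
\[
\log(1/\lambda_1)+\rho\log(\lambda_3/\lambda_1).
\]
Let $\varphi(\xi)$ be the supremum of the depths of all models of all elements of $\pm\xi+S'(E)$.

A model with a basis is \emph{adapted} if Proposition \ref{integral}(a) applies outside a fixed finite set of places, and Proposition \ref{integral}(b) applies, with fixed compact sets, at those places. At infinity we use $(f_\infty,X^{-1}\cdot\vec a)$.

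\begin{lemma}\label{adapt}
{\rm(a)} A model of $\xi$ of depth at least $\varphi(\xi)-\frac1{10}$ is adapted in every reduced basis.

{\rm(b)} If $\varphi(\xi)\le K$, then every model of $\xi$ is adapted in every basis with $|s_i|\le R$. Here the finite set and the compact sets depend on $K$ and $R$.
\end{lemma}

\begin{proof}
Consider the two operations
\begin{equation}\label{ops}
f\mapsto b^{-1}f(bs_1,s_2,s_3),\qquad f\mapsto b^{-2}f(bs_1,bs_2,s_3),
\end{equation}
performed at one place $v$, with $|b|_v<1$. If $p\mid g$, the first preserves integrality for $b=p$. If $g$ is primitive and $Z$ contains a nonregular point, this point is the unique multiple root of $g$ modulo $p$. After we move it to $(0:0:1)$, the second operation preserves integrality for $b=p$. Likewise, at any fixed place and for any fixed $b$, one of the operations keeps $f$ integral, or keeps $f_\infty$ bounded independently of $b$, once the cubic is close enough to one that is not smooth along $Z$.

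Each operation passes to a sublattice containing $s_1$, or enlarges the norm without changing $|s_1|$. It multiplies the covolume by at least $|b|_v^{-1}$. After rescaling, $|s_1|$ is therefore multiplied by at most $|b|_v^{1/3}$. If $s_1$ is shortest, then $\lambda_3/\lambda_1$ does not decrease. At infinity a further bounded adjustment gives a model. So in (a) no operation is possible at a prime, and $|b|$ is bounded below at infinity. In (b), $|b|_v$ is bounded below in terms of $K$ and $R$.
\end{proof}

\section{Selmer elements coming from small points}

\begin{proposition}\label{small}
There is $c>0$ with the following property. The number of pairs consisting of $E\in F_2$ with $|\vec a|\le X$ and a point $(x/q^2,y/q^3)\in E(\Q)$ in lowest terms, with
\[
1\le q\le X,\qquad|x|\le X^4,\qquad x/q^2\notin\{a_2,a_2',a_2''\},
\]
is $O(X^{8-c})$.
\end{proposition}

\begin{proof}
Put $(x_1,x_2,x_3)=(x-a_2q^2,x-a_2'q^2,x-a_2''q^2)$ and $y'=y+a_1qx+a_3q^3$. Then $yy'=x_1x_2x_3\ne0$. So we can write $x_i=b_ic_i$ with $y=b_1b_2b_3$ and $y'=c_1c_2c_3$, all factors being prime to $q$. It suffices to count the tuples $(q,a_1,b_i,c_i)$. They satisfy
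\begin{align}
x_i&\equiv x_1\pmod{q^2},&x_i&=x_1+O(X^2q^2),\label{s1}\\
y'-y&\equiv a_1qx_1\pmod{q^3},&y'-y&=a_1qx_1+O(X^3q^3).\label{s2}
\end{align}

Let $m_i\ll X^2$ be the one of $b_i,c_i$ that is smaller in absolute value, and suppose $|m_3|$ is least. Fix $q$, $a_1$, the $m_i$, and which factors they are. Then $y'/y=\prod(x_i/m_i^2)^{\pm1}$. Hence, for a known $\varrho$ and a known $k\in\{\pm1,\pm3\}$,
\[
\varrho x_1^k\equiv1+a_1qx_1/y\pmod{q^2}.
\]
Solving first modulo $q$ and then modulo $q^2$ leaves $O(X^\eps)$ classes for $x_1$.

Next put $h=Xq|x_1|^{-1/2}$. If $h$ is small, then $x_1>0$ and $y=\pm x_1^{3/2}(1+O(h))$, so
\[
\varrho x_1^k=1\pm a_1qx_1^{-1/2}+O(h^2).
\]
This determines $x_1$ with relative error $O(h)$, and then with relative error $O(h^2)$. Whether or not $h$ is small, $x_1$ lies in $O(1)$ intervals of length $O(X^2q^2)$.

As $m_i\mid x_i$, there are $O(X^{4+\eps}/|m_1m_2|)$ choices for $x_1,x_2$. Then \eqref{s2} determines $x_3/m_3$ modulo $q^3$, which leaves $O(1+X^2/(q|m_3|))$ choices. Summing, we find that the tuples with $q\le X^{1-\delta}$ or $|m_3|\le X^{2-\delta}$ number $O(X^{8-\delta+\eps})$.

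For the remaining tuples, $q>X^{1-\delta}$ and $b_i,c_i\ll X^{2+\delta}$. Write $\lesssim$ for an inequality up to a factor $X^{O(\delta)}$. Fix $q$, and let $r\equiv c_2/b_1\equiv c_1/b_2\pmod{q^2}$. Each class of $r$ modulo $q$ comes from $\lesssim X^5$ quadruples $(b_1,c_1,b_2,c_2)$.

Given the quadruple, we have $b_3\equiv r^2c_3$ and $b_3c_3\equiv x_1$ modulo $q$. This leaves $O(X^\eps)$ classes for $(b_3,c_3)$ modulo $q$. Two solutions $(a_1,b_3,c_3)$ in one class differ by $(\alpha,q\beta,q\gamma)$, where $|\alpha|,|\beta|,|\gamma|\lesssim X$. By \eqref{s1} and \eqref{s2},
\[
\beta\equiv-r^2\gamma\pmod q,\qquad\alpha\equiv r\gamma-\beta/r\pmod{q^2}.
\]
It follows that $\alpha\equiv2r\gamma\pmod q$ and that $\alpha^2+4\beta\gamma=jq^2$ with $|j|\lesssim1$. The number $d=\gcd(\gamma,q)$ divides $\alpha$ and $\beta$. For given $d$, the divisor bound leaves $\lesssim X/d$ triples $(\alpha,\beta,\gamma)$, and each allows at most $2d$ classes of $r$ modulo $q$. So there are $\lesssim X$ choices of $(r\bmod q,\alpha,\beta,\gamma)$.

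The remaining tuples thus number $\lesssim X\cdot X^5\cdot X=X^7$. We conclude by taking $\delta$ small.
\end{proof}

Let $\mathcal S(X)$ be the set of pairs $(\vec a,\xi)$ with $\vec a\in\mathcal A(X)$ and $\xi\in S(E)\setminus S'(E)$. Call such a pair \emph{exceptional} if $\pm\xi+S'(E)$ contains the class of a point counted by Proposition \ref{small} with $X^{1+4\eta}$ in place of $X$. We fix $\eta>0$ so small that there are $o(X^8)$ exceptional pairs.

\begin{corollary}\label{nondeg}
Let $X$ be large and let $(\vec a,\xi)\in\mathcal S(X)$ be nonexceptional. Then every model of $\xi$ satisfies
\[
z_3\le(\tfrac23-\eta)\log X,\qquad z_3-z_1\le\log X+O(1).
\]
Moreover, $D\ne0$ in every reduced basis and in every basis of bounded length.
\end{corollary}

\begin{proof}
The covering map sends a primitive zero $o$ of $f$ to a point of class $\pm\xi$ with short Weierstrass coordinate $\mathsf T(o)/\mathsf H(o)^2$. Here $\mathsf H$ is the Hessian, and $\mathsf T$ is a sextic covariant of degree $8$ in $f$ \cite{ART}. If $z_3>(\frac23-\eta)\log X$, then $o=(0,0,1)$ is a zero of $f$, with $\mathsf H(o)\ll X^{1+3\eta}$ and $\mathsf T(o)\ll X^{4+6\eta}$. So the pair is exceptional.

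Suppose $D=0$. Then $\nabla f(o)=bs_1$ for a primitive zero $o$ and an integer $b\ne0$. Put $o$ at $(0,0,1)$. The second operation in \eqref{ops} then preserves integrality, so $\mathsf H(o)/b^2$ and $\mathsf T(o)/b^4$ have bounded denominators. Now apply the same operation to $f/X$ in orthonormal coordinates, where the role of $b$ is played by $|b||s_1|/(X|o|^2)$. This gives
\[
\mathsf H(o)/b^2\ll X|s_1|^2/|o|,\qquad\mathsf T(o)/b^4\ll X^4(|s_1|^2/|o|)^2.
\]
Here $|s_1|^2/|o|\ll e^{2z_1+z_3}\le1$, so again the pair is exceptional. Finally, if $z_3-z_1-\log X$ is large, then $g_2=g_3=0$ and so $D=0$.
\end{proof}

\section{Cutting off the cusps}

\subsection{The volume of the torus}

For integral $g$, the group $T_g(\Z_p)$ has volume $\kappa_p(g)^{-2}$, where
\begin{equation}\label{kappa}
\kappa_p(g)=\frac{p^2(p-1)}{\#(R_g/p)^\times}=1+\frac{\#{\rm Hom}_{\rm ring}(R_g,\F_p)-1}p+O(p^{-2}).
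\end{equation}
Any fixed power of $\kappa_p$ has mean $1+O(p^{-2})$ over $g$ modulo $p$. If $p\nmid g_3$, the same holds for the mean over $g_0$ alone.

For irreducible $g$, the product $\kappa(g)=\prod_p\kappa_p(g)$ converges. It differs from the residue of the Dedekind zeta function only in the factors at $p\mid D$. The product of the local measures $dt$ is the Tamagawa measure, so $[T_g]$ has volume $3^2=9$ by \cite{On}.

\begin{lemma}\label{moments}
Let $B_0\ge B_1\ge B_2\ge B_3\ge1$ be a geometric progression. Then the sum of $\kappa(g)^4$ over irreducible $g$ with $|g_i|\le B_i$ is $O(B_0B_1B_2B_3)$. If the $B_i$ are equal, then $\prod_{p>p_0}\kappa_p^2$ tends to $1$ in mean square as $B_0\to\infty$ and then $p_0\to\infty$.
\end{lemma}

\begin{proof}
We use a consequence of the zero density theorem of Kowalski and Michel \cite{KM}. There is $A>0$ such that, for all but $O(B_0^{1/2})$ noncyclic cubic fields of discriminant $O(B_0^4)$, the residue is asymptotic to its Euler product truncated at any point between $(\log B_0)^A$ and $B_0$. See \cite[\S\S3--4]{CK}, where the contour argument is given for the shortest of these products; it applies equally to the longer ones.

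Fix $g_1,g_2,g_3$ with $g_2^2\ne3g_1g_3$. Then $D$ is a quadratic polynomial in $g_0$ with nonzero discriminant, so it lies in a given square class for $O(B_0^\eps)$ values of $g_0$. The forms with $g_2^2=3g_1g_3$ make up a proportion $O(1/B_1)=O(B_0^{-2/3})$. Since $\kappa\ll B_0^\eps$, we may discard these forms and those of the omitted or cyclic fields.

Now expand the relevant power of the shortest product as $\sum_mh_m(g)$. Here $h_m$ has period $m$, and $|h_m|\le\prod_{p\mid m}O(1/p)$. The terms with $m>B_0^{1/2}$ contribute $o(1)$ by Rankin's trick. So the mean over $g_0$ is the product of the local means, up to $o(1)$. It is $\ll\prod_{p\mid g_3}(1+O(1/p))$, which is bounded on average over $g_3$. Averaging over all four coefficients gives the second claim.
\end{proof}

Let $\G_B(X)$ be the set of irreducible integral $g$ such that $|g_i|\le BX$, $|g_0g_3D|\ge X^6/B$, and the squarefull part of $g_0g_3D$ is at most $B$. Among forms with coefficients $O(X)$, the upper density of the complement tends to $0$ as $B\to\infty$. Indeed, there are $O(X^4/p^2)$ classes of irreducible forms with $D\ll X^4$ and $p^2\mid D$ \cite{DH}, and each has boundedly many representatives when $|D|\gg X^4$. The other square factors involve a prime $p\ll X$ dividing $g_0g_3$, and a direct count gives $O(X^4/p^2)$ for these.

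\subsection{Counting with a given line section}

Let $D\ne0$. Represent $t\in T_g(\A)$ by a pair of ideles $(\alpha,\beta)$ of absolute value one, and put
\[
M_{g,t}=\beta_\infty^{-1}\bigl(M_g(\Q)\cap\beta_fM_g(\hat\Z)\alpha_f^{-1}\bigr)\alpha_\infty\subset M_g(\R).
\]
This lattice has the same covolume as $M_g(\Z)$. The form $\det$ is integral on it, and $\det^*$ is integral on its dual. For rational $n$, the vector $t_f^{-1}n$ is integral exactly when $t_\infty^{-1}n\in\wedge^3M_{g,t}$.

Given a shape $z$, we put a norm on $R_g\otimes\R$ by declaring orthonormal the standard basis for the line section of $f_\infty$. The standard basis of $R_g$ then has lengths $1$, $Xe^{z_1-z_3}$ and $Xe^{z_1-z_2}$. These are all $\gg1$, since $D\ne0$. Both $R_g$ and $M_g$ have covolume $\asymp X^2e^{3z_1}$.

\begin{lemma}\label{fiber}
Let $f$ be an adapted model of $\xi$, of shape $z$ and with $D\ne0$. Then for some $t$ the vector $t_\infty^{-1}n$ is, up to a factor in a fixed finite set, the Pl\"ucker vector of a primitive sublattice $N\subset M_{g,t}$ of covolume $\asymp X$. After rescaling, $N^*$ and $M_{g,t}/N$ are within bounded distance of models of elements of $\pm\xi+S'(E)$.

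For given $z$ and irreducible $g$, the number of $U(\Q)$-orbits of $(f,\vec a)$ for which these two models have shapes $z'$ and $z''$ is
\[
\ll X^4\kappa(g)^2e^{-3z_1+\Sigma},\qquad\text{where}\quad\Sigma=\sum_{i,j}(z_1+z_i'+z_j'')^+.
\]
For reducible $g$, the same bound holds with $X^\eps$ in place of $\kappa(g)^2$.
\end{lemma}

\begin{proof}
Proposition \ref{integral} gives $t$ such that $t^{-1}n$ has bounded denominator and norm $O(X)$. By Proposition \ref{good}(d), $\vec a$ is regular and homogeneous in $n$. Since $\vec a_0$ is minimal and $|\vec a|\gg X$, the vector $t^{-1}n$ is primitive up to a bounded factor and has norm $\asymp X$.

The cubics $f_n$ and $cf_n^\perp$ have bounded denominators, and their lattices of linear forms are $N^*$ and $M_{g,t}/N$. They have norm $O(X)$ after rescaling. For the second, note that $\det^*$ has norm $O(X^2e^{3z_1})$ while $N^\perp$ has covolume $\asymp X^{-1}e^{-3z_1}$. Theorem \ref{param} and Proposition \ref{const}(a) now give the first part.

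The pairs of elements of $R_g\otimes\R$ close to $1$ form a neighborhood $\mathcal U\subset T_g(\R)$ of volume $\asymp X^{-4}e^{-6z_1}$. Only boundedly many elements of $R_g$ have bounded norm. Hence $[T_g]$ is covered by $O(X^4e^{6z_1}\kappa(g)^2)$ translates of $\mathcal U\,T_g(\hat\Z)$, and we may take $t$ from a set of that size.

If $g$ is reducible, we first bound $t$. The two plane images of $C$ are smooth, with bounded denominators and norm $O(X)$. So the minima of the lattices $\alpha R_g$ and $\beta R_g$ lie between fixed powers of $X$. The idempotents of $R_g\otimes\Q$ have height $X^{O(1)}$, so the same holds for the covolumes of the sublattices they cut out. Thus every rational character $\chi$ has $\log|\chi(t)|\ll\log X$. By the class number formula, this region needs $O(X^{4+\eps}e^{6z_1})$ translates.

Finally, fix $t$. The minima of $N$ are $\asymp X^{1/3}e^{-z_i'}$, and those of $M_{g,t}/N$ are $\asymp X^{1/3}e^{z_1+z_j''}$. Choose a reduced basis of $N$ one vector at a time, in increasing order of length, each modulo the preceding ones. If any completion exists, the quotient lattice has a basis whose Gram--Schmidt lengths are comparable to the remaining minima of $N$ and those of $M_{g,t}/N$. A lattice with Gram--Schmidt lengths $l_j$ has $O(\prod_j\max(1,l/l_j))$ vectors of length $O(l)$. So the number of $N$ is
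\[
\ll\exp\sum_{i,j}(-z_1-z_i'-z_j'')^+=e^{-9z_1+\Sigma}.\qedhere
\]
\end{proof}

\subsection{The contribution of the cusps}

\begin{proposition}\label{cusp}
For suitable $\rho,c>0$, the number of $(\vec a,\xi)\in\mathcal S(X)$ with $\varphi(\xi)>K$ is $O(e^{-cK}X^8)+o(X^8)$. In particular, $\#\mathcal S(X)\ll X^8$.
\end{proposition}

\begin{proof}
Discard the exceptional pairs. At the cost of a factor $18$, we may assume that $\xi$ itself has a model as in Lemma \ref{adapt}(a). Let $z$ be its shape, and put $\tau=-z_1$ and $\varphi=\tau+\rho(z_3-z_1)$.

The shapes $z'$ and $z''$ have depth at most $\varphi+O(1)$. So, up to $O(1)$, they lie in the triangle with vertices
\[
0,\qquad A=\alpha(-2,1,1),\qquad A'=\beta(-1,-1,2),\qquad\text{where}\quad\alpha=\frac\varphi{2+3\rho},\quad\beta=\frac\varphi{1+3\rho}.
\]
The shape $z$ lies on the edge $AA'$, so $\alpha\le\beta\le\tau\le2\alpha$. The function $\Sigma$ is convex in $z'$ and in $z''$. At the pairs of vertices $(A',A')$, $(A,A')$, $(A,A)$ and $(0,A')$ it takes the values
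\begin{equation}\label{vertices}
4\beta-\tau,\qquad2\alpha+4\beta-2\tau,\qquad8\alpha-4\tau,\qquad6\beta-3\tau,
\end{equation}
and it vanishes at $(0,0)$ and $(0,A)$. The second value is the largest.

The model has $\gg e^{z_3-z_2}$ reduced bases $(s_1,s_2,s_3+js_2)$. They give distinct forms $g$, all in a box with sides $B_i\asymp Xe^{-(3-i)z_2-iz_3}$. The product of the sides is $\asymp X^4e^{6z_1}$.

If $g$ is irreducible, then $B_3\gg1$. By Lemmas \ref{moments} and \ref{fiber}, the number of $\xi$ with given $z,z',z''$ is
\begin{equation}\label{irr}
\ll X^8e^{\Sigma-2(z_3-z_1)}.
\end{equation}
The function $2\alpha+4\beta-2\tau-2(z_3-z_1)$ is affine in $z$. It equals $4\beta-8\alpha$ at $z=A$ and $2\alpha-4\beta$ at $z=A'$. Both values are at most $-c\varphi$ for some $c>0$, because $\rho>0$. Summing over shapes gives the first term of the proposition.

If $g$ is reducible, then $B_2\gg1$, and the divisor bound shows that the box contains $O(X^\eps B_0B_1B_2)$ reducible forms. So \eqref{irr} is multiplied by $X^\eps/B_3$ and becomes
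\[
X^{8+\eps}\exp\bigl((\Sigma-3\tau)+(z_3-z_1-\log X)\bigr).
\]
Divide all shapes by $\log X$. By Corollary \ref{nondeg}, they then range over a compact set on which $z_3-z_1\le1$ and $z_3',z_3''\le\frac23-\eta$.

First take $\rho=0$. By \eqref{vertices}, $\Sigma\le3\tau$, with equality only if $z'$ or $z''$ equals $\tau(-1,-1,2)$. In that case $z_3-z_1\le3\tau\le1-\frac32\eta$. So the exponent is negative throughout the compact set. It remains so for all sufficiently small $\rho>0$, and we fix such a $\rho$. The reducible forms then contribute $o(X^8)$.
\end{proof}

\begin{corollary}\label{body}
Fix $K$ and $R$. Consider the models of nonexceptional pairs in $\mathcal S(X)$ with $\varphi(\xi)\le K$, written in bases with $|s_i|\le R$. Their lattices $X^{-1/3}M_{g,t}$ lie in a fixed compact set. For every $\eps>0$ there is $B$ such that those with $g\notin\G_B(X)$ form at most $\eps X^8+o(X^8)$ orbits under $U(\Q)$.
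\end{corollary}

\begin{proof}
By Lemma \ref{adapt}(b) and Corollary \ref{nondeg}, Lemma \ref{fiber} applies with $z,z',z''$ bounded. This gives the first claim. The second follows from Lemma \ref{moments} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Equidistribution in the main body}

Fix a large $B$; implied constants may depend on it. For $g\in\G_B(X)$, the basis of idempotents identifies $M_g(\R)$ with a fixed real vector space, and $T_g(\R)$ with a fixed noncompact subgroup $T\subset\SL_6(\R)$. These depend only on the sign of $D$, and we treat the two signs separately. Let $\Lambda(g,t)$ be the lattice $M_{g,t}$ rescaled to covolume one.

Let $\mu_X$ be the measure $X^{-4}\kappa(g)^2dt$ on the pairs $(g,t)$ with $g\in\G_B(X)$ and $t\in[T_g]$. It has bounded mass. By a \emph{test function} we mean a product $\phi=\prod\phi_v$ of continuous, compactly supported functions on the spaces $\N(\Q_v)$, where $\phi_p$ is locally constant and is the characteristic function of $\N(\Z_p)$ for almost all $p$. We write $\phi_X$ for the same product with real factor $\phi_\infty(g/X,n/X)$.

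\begin{theorem}\label{equi}
The following hold for $\mu_X$, and for its restriction to any subsets of the sets $\G_B(X)$.
\begin{enumerate}
\item[\rm(a)] The distributions of $(g/X,\Lambda(g,t))$ are tight. Every weak limit is the product of an absolutely continuous measure and the invariant measure on lattices.
\item[\rm(b)] For a test function $\phi$, the quantity
\[
\int\Bigl(\chi(\Lambda(g,t))\sum_{(g,n)\in\N(\Q)}\phi_X(g,t^{-1}n)-\int\phi_X(g,n)\,dn\Bigr)d\mu_X
\]
tends to $0$ as $X\to\infty$ and then the compactly supported cutoff $\chi$ increases to $1$. The inner integral is adelic.
\end{enumerate}
\end{theorem}

\subsection{No escape of mass}

We bound the number of short vectors by a sieve. Sieve bounds were applied to torus packets in \cite{Kh}.

\begin{lemma}\label{tight}
The $\mu_X$-measure of the pairs for which $\Lambda(g,t)$ has a nonzero vector of length at most $\eps$ is $O(\eps^6)+o(1)$.
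\end{lemma}

\begin{proof}
We may discard the fields omitted in the proof of Lemma \ref{moments}. Let $k_6$ be the splitting field of $g$, and let $k_2=\Q(\sqrt D)$. The entry $m_{12}$ identifies $M_g(\Q)$ with $k_6$. The group of pairs $(\alpha,\beta)$ then acts through the torus of elements of $k_6^\times$ whose norm to $k_2$ lies in $\Gm$.

By \eqref{Mg} below, applied locally, $M_g(\Z)$ is within bounded index of a fractional ideal of relative norm $(1/\sqrt D)$. So for a short vector $m\in M_{g,t}$, the number
\[
\nu=\sqrt D\,m_{12}m_{23}m_{31}
\]
is a nonzero element of $k_2$ with bounded denominator. Both of its conjugates are $O(\eps^3X^3)$.

The number $\nu$ determines the rational orbit of $m$. The finite part of $t$ is then determined, up to $T_g(\hat\Z)$ and $O(1)$ choices, by an ideal of $k_6$ with bounded denominator and relative norm $(\nu)$. The real part of $t$ ranges over a set of volume $O(X^{-4}l(\nu)^4)$, where $l(\nu)=1+\log^+(\eps^3X^3/\min(|\nu|,|\bar\nu|))$. Clear denominators and write $\nu=x+y\sqrt D$. The integral over $[T_g]$ of the number of short vectors is then
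\[
\ll\kappa(g)^{-2}X^{-4}\sum_{y\ll\eps^3X}\ \sum_{x\ll\eps^3X^3}r(|x^2-Dy^2|)\,l(\nu)^4.
\]
Here $r$ is multiplicative and bounded by the sixfold divisor function. We have $r(p)=3$ if $p\mid D$ or $p$ splits completely in $k_6$, and $r(p)=0$ otherwise.

The terms with $y=0$ or $\min(|\nu|,|\bar\nu|)\le X$ are negligible by the divisor bound. For the rest we use Henriot's form of the Nair--Tenenbaum bound, which is uniform in the discriminant \cite{He}. It bounds the sum of $r(|x^2-Dy^2|)$ over an interval of length $X$ by a constant times
\[
X\prod_{p\mid Dy}(1+1/p)^{O(1)}\prod_{2<p\le X}\Bigl(1+\frac{(1+(\frac Dp))(r(p)-1)}p\Bigr).
\]
The numerator is $4$, $-2$ or $0$ according as $g$ has three, zero or one roots modulo $p\nmid D$. By \eqref{kappa}, the last product is $\asymp\kappa(g)^2$, apart from the factors at $p\mid D$. The integral is therefore $\ll\eps^6\prod_{p\mid D}(1+1/p)^{O(1)}+o(1)$. This product is bounded in mean square over $g$, so Lemma \ref{moments} completes the proof.
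\end{proof}

\subsection{The group $E_6$}

Let $J$ be the space of triples of $3\times3$ matrices, with the cubic form
\[
\det A_1+\det A_2+\det A_3-{\rm tr}(A_1A_2A_3).
\]
Its stabilizer is the split simply connected group of type $E_6$. Let $G$ be the adjoint group. Let $H\subset G$ be the image of $\SL_3^3$, acting by $A_i\mapsto h_iA_ih_{i+1}^{-1}$. This is a maximal connected subgroup.

Let $\O\subset{\rm Lie}(G)$ be the orbit of a root vector. The map $v\mapsto vJ$ identifies $\O/\Gm$ with the variety of six-dimensional subspaces of $J$ on which the gradient of the cubic form vanishes (see \cite{GC}). The line $\wedge^6(vJ)$ is the cube of the line spanned by $v$. The stabilizer of $v$ is an extension of $\SL_6/\mu_3$ by a unipotent group.

We need one explicit element. Put $\iota(A)=A_{21}E_{13}-A_{31}E_{12}$, where the $E_{ij}$ are the elementary matrices, and
\[
e(A_1,A_2,A_3)=(\iota A_2,\iota A_3,\iota A_1).
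\]
The derivative of $\det A_1$ in the direction $\iota A_2$ is ${\rm tr}(A_1A_2\,\iota A_1)$. So $e\in{\rm Lie}(G)$, and $e^2=0$. Let $\gamma_p=1+e/p\in G(\Q_p)$.

\begin{lemma}\label{e6}
For monic $g$ $($that is, $g_3=1)$, identify $J$ with $\End(R_g)^3$ by the basis $1,\theta,\theta^2$. There is a polynomial map $g\mapsto v(g)\in\O$, integral at large primes, with the following properties.
\begin{enumerate}
\item[\rm(a)] The first projection identifies $v(g)J$ with $M_g$, integrally. The torus $T_g$, embedded in $H$ by $(\alpha,\beta)\mapsto(\beta,\alpha,(\alpha\beta)^{-1})$, fixes $v(g)$.
\item[\rm(b)] If $D\ne0$, then $T_g$ has bounded index in the stabilizer of $v(g)$ in $H$. Up to translation of $\theta$, boundedly many such $g$ give the same $H$-orbit.
\item[\rm(c)] Let $p$ be large, and let $g$ be integral with $p\,\|\,g_3$ and $p\nmid D$. There is $h\in H(\Q_p)$ such that $v=v(g/g_3)$ lies in $h\gamma_p\O(\Z_p)$, and such that $vJ\cap h\gamma_pJ(\Z_p)$ is, up to scaling, a $T_g(\Q_p)$-translate of $M_g(\Z_p)$.
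\item[\rm(d)] The group $H(\Q_p)\cap\gamma_pG(\Z_p)\gamma_p^{-1}$ is a subgroup of $H(\Z_p)$ of index $(p^3-1)^3/(p-1)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\theta_i$ be the roots of $g$. Throughout, $\{i,j,k\}=\{1,2,3\}$ and $d_i=(\theta_i-\theta_j)(\theta_i-\theta_k)$, so that $\sum1/d_i=0$. In the basis of idempotents, the integral endomorphisms have entries $q(\theta_a,\theta_b)/d_b$ with $q$ an integral polynomial. The diagonal vanishes exactly when $q$ can be taken divisible by the difference of its arguments. Hence
\begin{equation}\label{Mg}
M_g=\Bigl\{m:\ m_{ii}=0,\ m_{ij}=\frac{q(\theta_i,\theta_j,\theta_k)}{\theta_j-\theta_k}\text{ with $q$ an integral polynomial}\Bigr\}.
\end{equation}
A cyclic permutation of the arguments of $q$ gives an automorphism $\sigma$ of order $3$, with $(\sigma m)_{ki}=(d_k/d_i)m_{ij}$.

The adjugate of $m$ equals $(\sigma m)(\sigma^2m)$. Indeed, both have $(j,i)$ entry $m_{jk}m_{ki}$, and their $(j,j)$ entries agree because $d_j/d_i+d_j/d_k=-1$. So the gradient vanishes on the subspace $\{(m,\sigma m,\sigma^2m)\}$. Line bundles on affine space are trivial, so this subspace is $v(g)J$ for a polynomial $v(g)$. The cube of $v(g)$ is a constant multiple of the generator of $\wedge^6M_g$. The torus preserves both the subspace and this generator. In the formula for its embedding, $\alpha$ and $\beta$ are scaled to have norm one.

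(b) Suppose $hv(g)=v(g')$. The annihilator of $M_g$ is the space of diagonal matrices, which contains just three lines of rank one. So, after renumbering roots, the components of $h$ are diagonal, say with entries $x_i,y_i,z_i$. They divide the ratio $(\sigma m)_{ki}/m_{ij}$ by $x_iy_iz_i$. Thus $d_j/d_k$ is unchanged, and the roots of $g'$ are $b\theta_i+b'$ for some $b,b'$. It follows that $x_iy_iz_i=1$, which defines $T_g$. Comparing the generators of $\wedge^6$ gives $b^6=1$.

(c) Number the roots so that $v_p(\theta_1)=-1$. Then $d_1,d_2,d_3$ have valuations $-2,-1,-1$. Form $e$ in the basis of idempotents, and let $b\equiv-d_1/d_2$ modulo integers. The first row of $m+b\,\iota(\sigma m)$ is
\[
\bigl(0,\ (d_1/d_3-b)(\sigma m)_{31},\ (d_1/d_2+b)(\sigma m)_{21}\bigr),
\]
and both coefficients are integral. The same holds cyclically. So $(1+be)(m,\sigma m,\sigma^2m)$ is integral exactly when the last two rows of $m,\sigma m,\sigma^2m$ are. This says that $m\in{\rm diag}(p^{-1},1,1)M_g$.

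This lattice has the covolume of $M_{g/g_3}$. Hence $v(g/g_3)$ is primitive for the lattice $(1-be)\End(R_g)^3$. Take $b=\frac12(d_1/d_3-d_1/d_2)$, which changes sign when $\theta_2$ and $\theta_3$ are exchanged. A change of the last two basis vectors multiplies $e$ by its determinant or the inverse. So $-be$ becomes $e/p$ in a suitable $\Z_p$-basis of $R_g$. We take for $h$ the simultaneous conjugation to this basis.

(d) We have $\gamma_p^{-1}h\gamma_p=h+(he-eh)/p-ehe/p^2$. The three terms shift the three summands of $J$ by different amounts, so each must be integral. The first two say that $h\in H(\Z_p)$ fixes $e$ modulo $p$. Each $h_i$ then fixes the first coordinate line modulo $p$, which gives $\iota(h_i\iota(A)h_{i+1}^{-1})\equiv0\pmod{p^2}$. So the third term is integral. The orbit of $e$ modulo $p$ is the set of nonzero decomposable tensors in $(\F_p^3)^{\otimes3}$.
\end{proof}

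\subsection{Averaging over orbits of $H$}

For $\ell\ne0$, let $\gamma_\ell\in G(\A)$ be the product of the $\gamma_p$ with $p\mid\ell$ and $p>B$. The main theorem of \cite{EMMV} concerns a simply connected semisimple group with maximal image in $G$. It states that the mean of a smooth, compactly supported function $\Theta$ over a translate of the adelic period differs from its mean over the corresponding orbit of the simply connected cover of $G$ by $O({\rm vol}^{-c}\|\Theta\|)$. Here ${\rm vol}$ is the volume of the translated period, and $\|\Theta\|$ is a Sobolev norm that grows polynomially with the level.

If $\ell=g_3$ for some $g\in\G_B(X)$, then Lemma \ref{e6}(d) gives ${\rm vol}\gg X^7$ for the translates by $h\gamma_\ell$, $h\in H(\A)$. Writing $\bar\Theta$ for the largest of the limiting means, we obtain, for $\Theta\ge0$,
\begin{equation}\label{emmv}
\int_{[H]}\Theta(h\gamma_\ell)\,dh\ll\bar\Theta+X^{-c}\|\Theta\|.
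\end{equation}

Let $\mathcal L$ be the manifold of pairs consisting of $v\in\O(\R)$ and a homothety class of lattices in $vJ$. For a smooth, compactly supported $\Psi\ge0$ on $\mathcal L$, put
\[
\Theta(\gamma)=\sum_v\Psi\bigl(\gamma_\infty^{-1}v,\ \gamma_\infty^{-1}(vJ\cap\gamma_fJ(\hat\Z))\bigr).
\]
The sum is over those $v\in\O(\Q)$ for which $\gamma^{-1}v$ lies in $\O(\Z_p)$ at each $p>B$, and in a fixed large compact open set at each $p\le B$. By the description of the stabilizer of $v$, the function $\Theta$ has compact support in $[G]$. Unfolding gives $\bar\Theta\ll\int_{\mathcal L}\Psi$.

Now unfold the left side of \eqref{emmv}, keeping only the orbits of $v(g/\ell)$ with $g\in\G_B(X)$ and $g_3=\ell$. Each orbit occurs $O(1)$ times, by Lemma \ref{e6}(b). Indeed, a translation relating two such forms has bounded size and bounded denominator, since each form has at least two integral roots at every $p>B$.

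In the integral over $T_g(\Q)\backslash H(\A)$, keep only the elements $th_gh'h$. Here $h_g$ is given by Lemma \ref{e6}(c) at the primes occurring in $\gamma_\ell$. The element $h'$ runs over the subgroup of $H(\hat\Z)$ given by Lemma \ref{e6}(d), and $h$ runs over a fixed neighborhood $\mathcal H$ of $1$ in $H(\R)$. The subgroup has volume $\gg X^{-7}\prod_{p\mid\ell}(1-1/p)^2$. Dividing by the measure on $T_g$ contributes $\asymp X^4$ at infinity. It contributes $\gg\kappa(g)^2$ at the finite places, because $T_g(\Z_p)$ is maximal compact for $p>B$. Therefore
\begin{equation}\label{unfold}
\int_{g_3=\ell}\int_{\mathcal H}\Psi\bigl(h^{-1}(v(g/\ell),\Lambda'(g,t))\bigr)\,dh\,d\mu_X\ll\frac1X\prod_{p\mid\ell}\Bigl(1-\frac1p\Bigr)^{-2}\bigl(\bar\Theta+X^{-c}\|\Theta\|\bigr).
\end{equation}
Here $\Lambda'(g,t)$ differs from $\Lambda(g,t)$ only by a bounded index at the primes $p\le B$. The factor in front of the last bracket has bounded sum over $0<|\ell|\le BX$.

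\begin{proof}[Proof of Theorem $\ref{equi}$]
(a) Tightness is Lemma \ref{tight}. The limiting distribution of $g/X$ is absolutely continuous by Lemma \ref{moments}.

Any limiting distribution of $\Lambda'$ is $T$-invariant, so its singular part is carried by a $T$-invariant null set $\mathcal E$. Consider the points $h^{-1}(v(g),\Lambda)$ with $h\in\mathcal H$, $g$ monic with $D\ne0$, and $\Lambda\in\mathcal E$. By Lemma \ref{e6}(b), those lying over a given $v$ form finitely many translates of $\mathcal E$. So they form a null set in $\mathcal L$. Summing \eqref{unfold} over $\ell$ and letting $X\to\infty$ shows that the singular part vanishes. The limiting distribution of $\Lambda$ is then absolutely continuous as well.

By Moore's theorem, the noncompact group $T$ acts ergodically on lattices. So this distribution is invariant. The same holds after any restriction on $g/X$, which gives the product structure.

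(b) By a partition of unity, we may suppose that $g$ (or $g/X$) stays in a small neighborhood at each of the finitely many relevant places. There we can trivialize $M_g$ continuously, together with its volume form and its torus. Then $(g,t)$ defines a point of $[\SL_6/\mu_3]$ modulo a fixed compact open subgroup. This space is a finite union of finite covers of the space of lattices. A limit measure on it is absolutely continuous by (a), and it is $T$-invariant. Hence it is $\SL_6(\R)$-invariant. On each component, the mean of the sum over $n$ is the adelic integral, by the mean value formula of Siegel and Weil \cite{We}.
\end{proof}

\section{Sieving to Selmer elements}

A \emph{bounded triple} is a pair $(g,t)$ as in \S7, with $\Lambda(g,t)$ in a fixed compact set, together with a primitive decomposable $n\in\wedge^3M_{g,t}$ of norm $O(X)$. We extend $\mu_X$ to triples by counting measure in $n$. At each $p>B$, a triple gives a point of $\N(\Z_p)$, well defined up to $T_g(\Z_p)$.

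\subsection{Primes up to a small power of $X$}

\begin{proposition}\label{medium}
There is $\delta>0$ such that, for $p_0>B$, the bounded triples with $p^2\mid\Delta(n)$ for some prime $p_0<p\le X^\delta$ have measure $O(1/p_0)+o(1)$.
\end{proposition}

\begin{proof}
Fix $p$. It cannot divide both $g_0$ and $g_3$, so by exchanging the variables we may assume $p\nmid g_3$.

The pairs $(v,n)$, with $v\in\O$ and $n\ne0$ decomposable in $\wedge^3(vJ)$, form a homogeneous space of dimension $32$. Modulo $p^2$, consider the $H$-translates of the pairs $(v(g),n)$ with $g$ monic, $g_2=0$ and $\Delta(n)=0$. By Proposition \ref{good}(c) and invariance under scaling and translation, there are $O(p^{22})$ such $(g,n)$. The group $T_g(\Z/p^2)$ has order $\gg p^8$ and permutes those with a given $g$. So there are $O(p^{48+22-8})$ translates, a proportion $O(p^{-2})$ of the whole space.

In the definition of $\Theta$, sum also over $n$ with a fixed smooth cutoff, and impose this congruence condition. Then $\bar\Theta\ll p^{-2}$ and $\|\Theta\|\ll p^{O(1)}$. The proof of \eqref{unfold} now bounds the measure for this $p$ by $O(p^{-2}+p^{O(1)}X^{-c})$. We conclude by summing over $p$.
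\end{proof}

\subsection{A geometric sieve for the larger primes}

\begin{proposition}\label{geom}
For every $\delta>0$, the bounded triples that reduce into $W$ modulo some prime $p>X^\delta$ have measure $o(1)$.
\end{proposition}

\begin{proof}
Call $n$ \emph{bad} if it has this property. The property does not involve the real component of $t$. Fix a large $m$ and elements $t_1,\dots,t_m\in T$. For a pair $(g,t)$, let $\mathcal F_j$ be the set of $n\in\wedge^3M_{g,t}$ that give a bounded triple after translation by $t_j$. Its size is $O(1)$, uniformly in $j$ and $m$. By $T$-invariance, the measure to be estimated is
\begin{equation}\label{avg}
\frac1m\int\sum_{j=1}^m\#\{n\in\mathcal F_j:n\text{ is bad}\}\,d\mu_X.
\end{equation}
If some $\mathcal F_j$ is nonempty, then $\Lambda(g,t)$ lies in a compact set depending on the $t_j$. In a reduced basis, all the $\mathcal F_j$ then lie in a fixed finite subset of $\wedge^3\Z^6$.

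\smallskip
\emph{Each prime accounts for boundedly many $j$.} Let $k$ be the dimension of the space of forms of degree $12$ on the Grassmannian. We claim that, for suitable $t_j$ and outside a set of lattices of measure $1/m$, no nonzero such form vanishes at $k$ vectors taken from distinct $\mathcal F_j$.

To see this, fix a large prime $q$ and pass to the principal congruence cover of level $q$. Each set $\mathcal F_j\bmod q$ has an $\SL_6(\F_q)$-invariant distribution. These sets become independent as the $t_j$ move apart, by mixing of all orders \cite{Mo}. Given fewer than $k$ vectors, choose a nonzero form modulo $q$ vanishing on them. It vanishes somewhere on the next set with probability $O(1/q)$. So, with probability $1-O_m(1/q)$, all the $k\times k$ evaluation determinants are nonzero modulo $q$. This proves the claim.

These determinants are bounded independently of $X$, so they are nonzero modulo $p>X^\delta$. The form $\Delta$ is nonzero modulo $p$ by Proposition \ref{good}(c), and it vanishes on $W$. So each such $p$ accounts for fewer than $k$ indices $j$. By Theorem \ref{equi}(a), the excluded pairs have measure $O(1/m)+o(1)$.

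\smallskip
\emph{There are few primes.} Consider the pairs $(g,b)$, where $b$ is a basis of $M_g$ of volume one. They form an irreducible variety of dimension $39$. Let $\mathcal V$ be the closure of the set of $(g,\det\circ\,b)$, where $\det\circ\,b$ is a cubic form in six variables. The stabilizer of $x_1x_2x_3+x_4x_5x_6$ has dimension $4$, so $\mathcal V$ is an irreducible cone of dimension $35$.

For primitive decomposable $n\in\wedge^3\Z^6$, let $W_n\subset\mathcal V$ be the closure of the image of $\{(g,b):(g,bn)\in W\}$. This set has dimension at most $37$, by Proposition \ref{good}(d). It is a union of four-dimensional orbits of pairs $(\alpha,\beta)$ of equal norm, and $\det\circ\,b$ is constant on these orbits. So $W_n$ is a cone of dimension at most $33$. The various $W_n$ are $\SL_6(\Z)$-translates of one another.

The Hilbert function of $\mathcal V$ in degree $d$ is $\gg d^{34}$, and that of $W_n$ is $O(d^{32})$, uniformly in $n$. So for any $O(m)$ vectors $n$ there is an integral form $\Pi$ of degree $O(\sqrt m)$ that vanishes on each $W_n$ but not on $\mathcal V$. Fix one for each possible value of $\bigcup_j\mathcal F_j$.

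Let $F$ be the form $\det$ in an oriented reduced basis of $M_{g,t}$. Then $(g,F)$ is an integral point of $\mathcal V$ of size $O_m(X)$. By Theorem \ref{equi}(a), $\Pi(g,F)\ne0$ outside a set of measure $o(1)$. For large $X$, every prime that makes one of the vectors bad divides $\Pi(g,F)$. So there are $O(\sqrt m/\delta)$ such primes.

\smallskip
It follows that \eqref{avg} is $O(1/m+1/(\delta\sqrt m))+o(1)$. Since $m$ is arbitrary, the proposition is proved.
\end{proof}

\subsection{A uniformity estimate for Selmer elements}

\begin{theorem}\label{unif}
For every $\eps>0$ there is $A$ such that, for all but $\eps X^8+o(X^8)$ pairs in $\mathcal S(X)$, we have $|\Delta|\ge X^{12}/A$ and the squarefull part of $\Delta$ is at most $A$.
\end{theorem}

\begin{proof}
By Proposition \ref{cusp} and Corollary \ref{body}, we may assume that the pair is nonexceptional, that $\varphi(\xi)\le K$, and that every model of $\xi$ has $g\in\G_B(X)$ in a reduced basis. By Lemma \ref{fiber}, each such model gives a set of bounded triples of measure $\gg X^{-8}$. A triple comes from $O(1)$ pairs, and $\Delta(n)/\Delta(\vec a)$ lies in a fixed finite set.

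Theorem \ref{equi}(b) now disposes of the pairs for which $\Delta$ is unusually small at a given place. Proposition \ref{medium} disposes of the square factors $p^2$ with $p_0<p\le X^\delta$.

Suppose that $p>X^\delta$ and $p^2\mid\Delta$. We use the transformation of \cite{BS}. If a model has irreducible nodal reduction, then its node is not a regular point, and the second operation in \eqref{ops} gives a model with reducible reduction. So we may choose a model $f$ whose reduction is not irreducible and nodal.

We claim that its triples reduce into $W$. Otherwise $p\nmid D$, and Proposition \ref{good}(a) gives an integral cubic in $U(\Q_p)f$ with irreducible nodal reduction. The two partial derivatives of $g$ are independent modulo $p$. Comparing the terms linear in $s_1$ shows that the element of $U$ is integral, a contradiction. Proposition \ref{geom} completes the proof.
\end{proof}

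\section{Proof of Theorems \ref{main}--\ref{rank}}

\subsection{Evaluation of the average}

Let $\omega_\infty\ge0$ be a continuous function with compact support in $\{\frac13<|\vec a|<2,\ \Delta\ne0\}$. Let $\omega_p$ be the characteristic function of a compact open set of vectors $m_0\cdot\vec a_0$, with $\vec a_0\in\Z_p^4$ minimal and $\Delta\ne0$. We assume that this set is $\{p^2\nmid\Delta\}$ for almost all $p$. Put $\omega(\vec a)=\omega_\infty(X^{-1}\cdot\vec a)\prod_p\omega_p(\vec a)$.

\begin{theorem}\label{eval}
We have
\[
\sum_{(\vec a,\xi)\in\mathcal S(X)}\omega(\vec a)=27X^8\prod_v\int\omega_v\,d\vec a+o(X^8).
\]
\end{theorem}

\begin{proof}
For large $X$, the curves that occur have no rational $3$-torsion. Otherwise, up to powers of $6$, we would have $\Delta=a^3(b^3-27a)$ and $c_4=b(b^3-24a)$ with integers $a,b$. Then $a$ is bounded, so $b\ll X$ and $\Delta\ll X^3$, which is impossible. Thus the rational stabilizers in $\PGL_3$ are trivial.

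\smallskip
\emph{Step 1: weights on cubics.} Choose continuous, compactly supported functions $w_v\ge0$ on $Y(\Q_v)$ such that $\int w_v(\gamma^{-1}y)\,d\gamma$ equals $\omega_v(\vec a)$ for soluble $y$ and $0$ otherwise. We take them invariant under $\PGL_3(\Z_p)$ or ${\rm SO}_3$, and supported on cubics that are integral or of norm at most $C_0$. For almost all $p$, we take $w_p$ constant on the integral $y$ with $p^2\nmid\Delta$. Since $\#(E(\Q_v)/3E(\Q_v))=|3|_v^{-1}\#E(\Q_v)[3]$, we have
\[
\int w_v\,dy=|3|_v^{-1}\int\omega_v\,d\vec a.
\]

\emph{Step 2: weights on lines.} Fix $\eps>0$. By Proposition \ref{cusp}, choose $K$ so that at most $\eps X^8+o(X^8)$ pairs have $\varphi(\xi)>K$. We also require that the lattices of depth greater than $K$ have invariant probability at most $\eps$.

For a lattice $V$ of rank $3$ and covolume one, put
\[
\mathsf E(V)=R^{-3}\sum_{s_1}\psi_1(|s_1|/R)\sum_{(s_2,s_3)}\psi_2(s_2,s_3).
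\]
Here $s_1$ runs over primitive vectors, and $(s_2,s_3)$ runs over oriented bases of $V/\Z s_1$, rescaled to covolume one. The function $\psi_1$ is a bump function on $[1,2]$ with $\int_{\R^3}\psi_1(|s|)\,ds=\zeta(3)$. The function $\psi_2\ge0$ is continuous, rotation-invariant and compactly supported. We choose it so that the inner sum is at most $1$, with equality when the quotient has no nonzero vector shorter than $\eps$.

For large $R$, we have $\mathsf E=1+O(\eps)$ on the lattices of depth at most $K$. Indeed, the $s_1$ with deficient inner sum lie in plane sublattices of covolume $O(\eps R^{1/2})$, and these contain $O(\eps^2R^3)$ of them in all. Moreover, $\mathsf E=O(1)$ everywhere, with an absolute constant. For if $\lambda_3\le2R$, there are $O(R^3)$ terms. Otherwise each quotient has a vector of length $O(R^{-3/2})$, and $\mathsf E=0$. In particular, the mean of $\mathsf E$ is $1+O(\eps)$.

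Write $\mathsf E$ as the sum over $U(\Q)\backslash\PGL_3(\Q)$ of a function $\psi=\prod_v\psi_{(v)}$ on $U(\A)\backslash\PGL_3(\A)$, where $\psi_{(p)}$ is the characteristic function of $U(\Q_p)\PGL_3(\Z_p)$. Put
\[
\beta_v(y)=\int\psi_{(v)}(\gamma)w_v(\gamma^{-1}y)\,d\gamma,
\]
and let $\beta=\prod\beta_v$, with the real argument scaled by $X^{-1}$. The sum of $\beta(y)$ over the $U(\Q)$-orbits belonging to one Selmer element is $\omega(\vec a)$ times an average of $\mathsf E$ over its models. So, up to $O(\eps X^8)$, the sum in the theorem equals $\sum_y\beta(y)$, taken over the orbits with $\xi\notin S'(E)$. The exceptional pairs and those with $\varphi(\xi)>K$ contribute $O(\eps X^8)$ to this. Since $\PGL_3$ has Tamagawa number $3$,
\begin{equation}\label{three}
\prod_v\int_{U\backslash Y}\beta_v=(3+O(\eps))\prod_v\int\omega_v\,d\vec a.
\end{equation}

\emph{Step 3: passage to the Grassmannian.} Multiply each $\beta_v$ by a cutoff keeping $g_0g_3D$ away from $0$. For large $p$, this cutoff is the condition $p^2\nmid g_0g_3D$. Also discard the reducible $g$. By Corollary \ref{body}, we can choose the cutoffs so that the sum changes by $O(\eps X^8)$ and \eqref{three} still holds. All remaining $g$ lie in some $\G_B(X)$.

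Choose compactly supported $\phi_v\ge0$ on the part $D\Delta\ne0$ of $\N(\Q_v)$ with $\int\phi_v(g,t^{-1}n)\,dt=\beta_v(y)$. By Proposition \ref{good}, for large $p$ we can take $\kappa_p^2$ times the characteristic function of the points of $\N(\Z_p)$ with $p^2\nmid\Delta$ and $p^2\nmid g_0g_3D$. By Theorem \ref{param}, the sum of $\beta(y)$ over all remaining orbits, including those with $\xi\in S'(E)$, is
\begin{equation}\label{final}
X^4\sum_g\int_{[T_g]}\sum_n\phi_X(g,t^{-1}n)\,dt.
\end{equation}
Insert a cutoff $\chi(\Lambda(g,t))$ equal to $1$ on a large compact set. By Corollary \ref{body}, this does not affect the nonexceptional pairs in $\mathcal S(X)$ with $\varphi(\xi)\le K$.

Now drop the condition $p^2\nmid\Delta$ for $p>p_0$. Theorem \ref{equi}(b) replaces the sum over $n$ by an integral. Its proof shows that the loss from $\chi$ depends only on the real factor, so this loss is small uniformly in $p_0$. Lemma \ref{moments} and the density estimate following it then evaluate the sum over $g$. Since $[T_g]$ has volume $9$, the result is
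\[
9X^8\prod_v\int\phi_v\,dg\,dn+O(\eps X^8)
\]
for large $p_0$ and $X$. By Proposition \ref{const}(c), the product formula and \eqref{three}, this equals $27X^8\prod_v\int\omega_v\,d\vec a+O(\eps X^8)$.

\smallskip
\emph{Step 4: the extra terms.} It remains to remove the terms added by dropping the conditions at $p>p_0$, and the terms with $\xi\in S'(E)$.

For the former, Propositions \ref{medium} and \ref{geom} leave only those terms for which every $p>p_0$ with $p^2\mid\Delta$ exceeds $X^\delta$, and $(g,n)$ reduces outside $W$ at each such $p$. By Proposition \ref{good}(a), these terms come from Selmer elements with $\vec a\in\mathcal A(X)$. There are $O(1/\delta)$ such primes, and each has $v_p(\Delta)\ll1/\delta$. At such a prime, each of $\O(Z),L_1,L_2$ has at most $v_p(\Delta)$ lattices of sections, up to scaling, that give an irreducible nodal model. Indeed, there is at most one for each component of the minimal regular model. So each Selmer element contributes $O_\delta(1)$ to \eqref{final}. The number of these elements is $o(X^8)$, by Theorem \ref{unif} if $\xi\notin S'(E)$ and by \cite[Theorem 9.1]{BH} if $\xi\in S'(E)$.

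For the latter, fix $i$ and $j$, and consider the terms with $\xi=iP+jP'$. At each large $p\le p_0$ we may restrict $w_p$ to this one local class. A proportion of the $\vec a$ modulo $p$, bounded below independently of $p$, has $3\mid\#E(\F_p)$ (compare \cite[\S\S7, 10]{BH}). So each restriction multiplies $\int w_p$ by at most a constant less than $1$. The upper bound from Step 3 now shows that these terms contribute $O(\eps X^8)$ once $p_0$ is large.

As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems $\ref{main}$ and $\ref{large}$]
By \cite[Theorem 9.1]{BH} (see also \cite{Ol}), the number of curves of bounded height in a large subfamily is asymptotic to the product of the local volumes.

First let $\Phi$ be a large subfamily of minimal curves, and scale it by $m_0$. Restrict to $X/2\le|\vec a|<X$, and impose the conditions $|\Delta|\ge X^{12}/A$, $v_p(\Delta)\le A$ for $p\le A$, and $p^2\nmid\Delta$ for $p>A$. Approximate the real region by continuous weights. Theorem \ref{eval} then shows that $S(E)\setminus S'(E)$ has average size $27$ on this set. Theorem \ref{unif} allows us to let $A\to\infty$. Summing over dyadic ranges gives the average $27$ on $\Phi$.

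For a general large $\Phi$ and each $m\ge1$, the minimal $\vec a$ with $m\cdot\vec a\in\Phi$ form a large subfamily. By Proposition \ref{cusp}, it contributes $O(X^8/m^8)$ elements, so we may sum over $m$. Adding the average size $9$ of $S'(E)$ gives $36$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{rank}$]
If $E$ has rank $r$, then $6(r-2)-3\le3^{r-2}\le\#S(E)/9$. The right side has average $4$, so the limsup of the average of $r$ is at most $2+\frac76$. By \cite[Theorem 10.1]{BH}, $100\%$ of the curves have $r\ge2$. If $\sigma$ is the upper density of the curves with $r\ge4$, then $1+8\sigma\le4$. Hence $\sigma\le\frac38$.
\end{proof}

\end{document}
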